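\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,latexsym}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\p}{\partial}
\newcommand{\ddc}{dd^c}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}
\title[Morse inequalities for Hessian operators]
{Transcendental Morse inequalities for Hessian operators on closed K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove strong Morse inequalities, in every degree, for the complex Hessian operators and their mixed versions on an arbitrary closed K\"ahler manifold. None of the cohomology classes involved has to be rational. In particular, a real $(1,1)$-class contains a strictly $k$-positive current as soon as one of its smooth representatives has positive Morse integral.
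\end{abstract}

\section{Introduction}

Let $(M,\omega)$ be a closed connected K\"ahler manifold of complex dimension $n$, and write $\ddc=\sqrt{-1}\p\bar\p$. Fix $1\le k\le n$ and K\"ahler forms $\kappa_1,\dots,\kappa_{n-k}$. We study the operator
\begin{equation}\label{operator}
\alpha\longmapsto \alpha^k\wedge\Omega,\qquad \Omega=\kappa_1\wedge\cdots\wedge\kappa_{n-k},
\end{equation}
on closed real $(1,1)$-forms. For $\Omega=\omega^{n-k}$ it is the complex Hessian operator. The mixed case appears in the work of Xiao \cite{X}.

The complex Hessian equation was solved on K\"ahler manifolds by Hou-Ma-Wu \cite{HMW} and Dinew-Ko\l odziej \cite{DK}, and on Hermitian manifolds by Zhang \cite{Z} and Sz\'ekelyhidi \cite{Sz}. These theorems start from a form which is admissible at every point. Here we ask what an arbitrary representative, admissible only on part of $M$, says about its class.

At each point the polynomial $t\mapsto(\alpha-t\omega)^k\wedge\Omega/\omega^n$ has $k$ real roots \cite{G}. We call the number of negative roots the \emph{index} of $\alpha$, and we put
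\[
M(\alpha,\le q)=\{x\in M:\ \alpha^k\wedge\Omega\neq0\text{ at }x,\text{ and the index is at most }q\}.
\]
The nondegenerate forms of index zero at $x$ make up the G\aa rding cone $\Gamma_x$. It is the usual cone $\Gamma_k$ when $\Omega=\omega^{n-k}$.

Suppose first that $k=n$. If $\alpha$ is the curvature of a line bundle, Demailly's holomorphic Morse inequalities \cite{D} bound the cohomology of the powers of the bundle by the integrals of $\alpha^n$ over the sets $M(\alpha,\le q)$. Boucksom-Demailly-P\u aun-Peternell \cite{BDPP} conjectured that the resulting lower bound for the volume holds for all real classes. For a difference of two nef classes, Popovici \cite{P} proved the qualitative part. Witt Nystr\"om \cite{WN} proved the volume bound on projective manifolds, and Tosatti \cite{T} recently proved it on K\"ahler manifolds. The bound by $\int_{M(\alpha,\le1)}\alpha^n$ on K\"ahler manifolds was then obtained in \cite{A1}.

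For $k<n$, Hessian versions of Tosatti's inequality for a difference of classes were proved in \cite{A2,A3}. Numerical criteria for solvability are given in \cite{FLZZ}. There is no space of holomorphic sections attached to \eqref{operator}, even for rational classes. We therefore state the Morse inequalities as a comparison between two representatives. Our main result is the following.

\begin{theorem}\label{main}
Let $M$ be a closed K\"ahler manifold and let $\Omega$ be as in \eqref{operator}. Let $\alpha$ and $\beta$ be cohomologous smooth closed real $(1,1)$-forms. Then for $1\le q\le k$,
\begin{equation}\label{morse}
(-1)^q\int_{M(\alpha,\le q)}\alpha^k\wedge\Omega\ \ge\ (-1)^q\int_{M(\beta,\le q-1)}\beta^k\wedge\Omega .
\end{equation}
\end{theorem}

For $k=n$ and an integral class, \eqref{morse} follows from Demailly's strong inequalities by eliminating the cohomology groups.

The case $q=1$ gives an existence theorem. Call a real $(1,1)$-current $T$ of order zero \emph{$k$-positive} if $T\wedge G\ge0$ for every continuous $(n-1,n-1)$-form $G$ which is nonnegative on $\Gamma_x$ for all $x$. Let $T_{ac}$ denote the absolutely continuous part of $T$.

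\begin{theorem}\label{existence}
Let $2\le k\le n$, and let $\alpha$ be a smooth closed real $(1,1)$-form with
\[
m:=\int_{M(\alpha,\le1)}\alpha^k\wedge\Omega>0 .
\]
For every smooth positive volume form $\mu$ of total mass $m$, there is a $k$-positive current $T=\alpha+\ddc u$ such that $T_{ac}^k\wedge\Omega\ge\mu$. Moreover, the class of $\alpha-\varepsilon\omega$ contains a $k$-positive current for small $\varepsilon>0$.
\end{theorem}

If $\alpha=A-B$, where $A$ and $B$ are closed and take values in the cones $\Gamma_x$, then $m\ge\int_M(A^k-kA^{k-1}\wedge B)\wedge\Omega$. So Theorem \ref{existence} contains the Morse inequality for a difference of admissible classes. In section 6 we also deduce \eqref{morse} for the operators of the $J$-equation and of the deformed Hermitian-Yang-Mills equation.

The main difficulty is that $M$ may contain no divisors. On a projective manifold an ample divisor would serve two purposes. Its class is trivial on its complement, and restriction to it replaces one factor $\alpha$ by a K\"ahler form. As a substitute we construct smooth semipositive forms $\omega+\ddc\psi$ whose mass lies almost entirely where $\psi$ is very negative. A cutoff near this set changes the Morse integrals very little. Localizing away from the set reduces the case $k=n$ to the trivial line bundle. Localizing onto the set lowers $k$ by one. In the second step we also prescribe the direction of the form, so that the index is preserved.

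The idea of concentrating a K\"ahler class on a small set comes from McCleerey \cite{Mc} and Tosatti \cite{T}. Tosatti uses a current supported on a Lebesgue null set, while our cutoffs require a set of small capacity. The repeated replacement by local divisors in section 3 is in the spirit of Wermer's construction \cite{W}. The oscillating potentials in section 5 are laminates, as in the calculus of variations, where \v Sver\'ak \cite{Sv} studied the real analogue of the Morse integrands. The only Morse theoretic input is Demailly's spectral theorem. We do not use the results of \cite{T,A1,A2,A3}. The K\"ahler condition is essential to our argument, and we do not settle the conjecture of \cite{BDPP} on general Hermitian manifolds.

Section 2 collects the algebraic and spectral facts. Section 3 contains the concentration theorem. We prove Theorem \ref{main} for $k=n$ in section 4 and for all $k$ in section 5. The applications are in section 6.

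\section{preliminaries}

We write $\omega_u=\omega+\ddc u$. The notation $\pm A\le S$ means $-S\le A\le S$. For bounded $\omega$-plurisubharmonic ($\omega$-psh) functions we use the Bedford-Taylor calculus freely, see \cite{BT,GZ}.

\subsection{Hyperbolic polynomials}
For a real $(1,1)$-form $A$ at a point, put
\[
P(A)=\frac{A^k\wedge\Omega}{\omega^n},\qquad P(A-t\omega)=P(\omega)\prod_{j=1}^k(\lambda_j(A)-t).
\]
We recall the following facts from \cite{G,HL}. The eigenvalues $\lambda_1\le\dots\le\lambda_k$ are real. The cone $\Gamma=\{\lambda_1>0\}$ is convex and contains the positive forms, and $P^{1/k}$ is concave on it. One has $\lambda_j(A+B)\ge\lambda_j(A)$ for $B\in\overline\Gamma$, so each $\lambda_j$ is Lipschitz. If $\omega$ is replaced by another element of $\Gamma$ in the definition of the eigenvalues, they stay real and keep their signs. In particular the index does not depend on $\omega$.

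For $q\ge-1$ define
\[
F_q(A)=\begin{cases}P(A),&\text{if the index of $A$ is at most $q$},\\ 0,&\text{otherwise}.\end{cases}
\]
The index is locally constant where $P\ne0$, so $F_q$ is continuous.

\begin{lemma}\label{lip}
If $\pm A\le S$ and $\pm B\le R$, then
\[
|F_q(A)|\,\omega^n\le C(\omega+S)^n,\qquad
|F_q(A+B)-F_q(A)|\,\omega^n\le C\,R\wedge(\omega+S+R)^{n-1},
\]
where $C$ depends only on $\omega$ and $\Omega$.
\end{lemma}

\begin{proof}
Suppose $\pm A_i\le S_i$. Writing $2A_i=(S_i+A_i)-(S_i-A_i)$ and expanding, we get
\[
|A_1\wedge\dots\wedge A_k\wedge\Omega|\le S_1\wedge\dots\wedge S_k\wedge\Omega .
\]
This gives the first bound. The function $s\mapsto F_q(A+sB)$ is continuous, and between consecutive zeros of $P(A+sB)$ it equals either $P(A+sB)$ or $0$. Its variation on $[0,1]$ is therefore at most $\int_0^1|\frac{d}{ds}P(A+sB)|\,ds$. This gives the second bound.
\end{proof}

Now let $k<n$ and write $\Omega=\kappa\wedge\Omega'$ with $\kappa=\kappa_1$. Put
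\[
Q(A)=\frac{A^{k+1}\wedge\Omega'}{(k+1)\,\omega^n},
\]
and let $F^Q_q$ be the functions defined by $Q$ and its index. Note that $P(A)=\frac{d}{ds}Q(A+s\kappa)|_{s=0}$. We introduce two linear functions of $B$:
\begin{equation}\label{defL}
c(B)=\frac{B\wedge\kappa^{n-1}}{\kappa^n},\qquad
L_A(B)=\frac{A^k\wedge B\wedge\Omega'}{\omega^n}-c(B)P(A).
\end{equation}
They satisfy $c(\kappa)=1$ and $L_A(\kappa)=0$.

\begin{lemma}\label{rankone}
If $\xi\ge0$ has rank at most one, then for all $A$ and $q$,
\[
|F^Q_q(A+\xi)-c(\xi)F_q(A)|\le 3|Q(A)|+3|L_A(\xi)| .
\]
\end{lemma}

\begin{proof}
Put $a=Q(A)$, $y=A^k\wedge\xi\wedge\Omega'/\omega^n$ and $z=c(\xi)P(A)$. Since $\xi\wedge\xi=0$, we have $Q(A+s\xi)=a+sy$. Also $L_A(\xi)=y-z$. If $|y|\le|a|$ or $yz\le0$, the left side is at most
\[
|a|+|y|+|z|\le3|a|+3|y-z| .
\]

Assume $|y|>|a|$ and $yz>0$. It suffices to show that the $Q$-index of $A+\xi$ equals the $P$-index of $A$, for then the left side is at most $|a+y-z|$. Our assumptions and both indices are unchanged by a small perturbation of $A$, so we may suppose $a\ne0$. Let $i$ be the $Q$-index of $A$.

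Rolle's theorem, applied to $s\mapsto Q(A+s\kappa)$, shows that the $P$-index of $A$ is $i-1$ or $i$. The $Q$-eigenvalues of $A+s\xi$ are nondecreasing and Lipschitz in $s$, and their product has at most one zero, which is simple. So at most one of them changes sign, and the $Q$-index of $A+\xi$ is also $i-1$ or $i$. Finally $Q(A+\xi)=a+y$ and $P(A)$ have the same sign. Hence the two indices have the same parity, and they are equal.
\end{proof}

\subsection{Demailly's spectral theorem}
Let $\varphi\in C^\infty(M)$ be real and let $U\subset M$ be an open set with smooth boundary. Give the $(0,j)$-forms the $L^2$ norm with weight $e^{-p\varphi}$. Let $N_j(U,\lambda,p)$ be the number of eigenvalues at most $\lambda p$ of the quadratic form $\|\bar\p s\|^2+\|\bar\p^*s\|^2$ on $U$, with Dirichlet boundary conditions. The following is proved in \cite[\S\S2--3]{D}, see also \cite[\S3.2]{MM}.

\begin{theorem}[Demailly]\label{weyl}
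There are functions $\nu_j(x,\lambda)\ge0$, nondecreasing in $\lambda$ and bounded for bounded $\lambda$, such that for $0<\lambda'<\lambda<\lambda''$,
\begin{align*}
\int_U\nu_j(\cdot,\lambda')\,\omega^n&\le\liminf_{p\to\infty}p^{-n}N_j(U,\lambda,p)\\
&\le\limsup_{p\to\infty}p^{-n}N_j(U,\lambda,p)\le\int_U\nu_j(\cdot,\lambda'')\,\omega^n .
\end{align*}
As $\lambda\downarrow0$, the form $(2\pi)^nn!\,\nu_j(\cdot,\lambda)\,\omega^n$ tends to $|(\ddc\varphi)^n|$ where $\ddc\varphi$ has exactly $j$ negative eigenvalues, and to $0$ elsewhere.
\end{theorem}

\section{concentration of a K\"ahler class}

In this section $\omega$ is any K\"ahler form on $M$.

\begin{theorem}\label{deep}
For every $t>0$ there are smooth $\omega$-psh functions $\psi_j$ with $-t\le\psi_j\le1$ such that
\[
\psi_j\to0\ \text{ in }L^1(M),\qquad
\int_M(\psi_j+t)\,\omega_{\psi_j}\wedge\omega^{n-1}\to0 .
\]
\end{theorem}

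Thus $\omega_{\psi_j}\to\omega$ weakly, while for every $s<t$ the mass of $\omega_{\psi_j}$ on $\{\psi_j>-s\}$ tends to zero. We first prove a local stability lemma of a familiar kind (compare \cite{Xi}).

\begin{lemma}\label{stab}
Let $u_j,\psi_j,v_j$ be uniformly bounded $\omega$-psh functions on an open set $U$, with $h_j:=\psi_j-u_j\ge0$. Suppose that
\[
\int_Uh_j\,\omega_{u_j}^i\wedge\omega^{n-i}\to0,\qquad 0\le i\le n .
\]
Then for every compact $K\subset U$ and $0\le l\le n-1$,
\[
\int_K(h_j\,\omega+dh_j\wedge d^ch_j)\wedge\omega_{v_j}^l\wedge\omega^{n-1-l}\to0 .
\]
\end{lemma}

\begin{proof}
We drop the index $j$. Consider the statement
\[
(S_l):\qquad \int_Kh\,\omega_v^l\wedge\omega_u^i\wedge\omega^{n-l-i}\to0\quad\text{for all $K$ and all $0\le i\le n-l$.}
\]
By assumption $(S_0)$ holds. Assume $(S_l)$ with $l\le n-1$. Let $R=\omega_v^l\wedge\omega_u^i\wedge\omega^{n-1-l-i}$, and let $\zeta\ge0$ be a test function on $U$. Integration by parts gives
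\[
\int d(\zeta h)\wedge d^c(\zeta h)\wedge R=\int\zeta^2h\,(\omega_u-\omega_\psi)\wedge R+\int h^2\,d\zeta\wedge d^c\zeta\wedge R .
\]
Since $h\,\omega_\psi\ge0$, the left side tends to zero by $(S_l)$. Taking $i=0$ we get the conclusion of the lemma for this $l$. By the Cauchy-Schwarz and Chern-Levine-Nirenberg inequalities we also get
\[
\int\zeta h\,(\omega_v-\omega)\wedge R=-\int d(\zeta h)\wedge d^cv\wedge R\to0 .
\]
This proves $(S_{l+1})$.
\end{proof}

For a smooth function $b$ with $\omega_b>0$, define
\begin{equation}\label{defI}
\begin{split}
I_b(f)&=\int_M(f-b)\,\omega_f\wedge\omega^{n-1}\\
&=\int_M(f-b)\,\omega_b\wedge\omega^{n-1}-\int_Md(f-b)\wedge d^c(f-b)\wedge\omega^{n-1}.
\end{split}
\end{equation}
We say that $b$ is \emph{good} if there are smooth $\omega$-psh functions $\psi_j\ge b$ with $\psi_j\to0$ in $L^1$ and $I_b(\psi_j)\to0$. By Hartogs' lemma, such functions satisfy $\psi_j\le1$ for large $j$.

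\begin{lemma}\label{dig}
Let $U\Subset U'$ be concentric coordinate balls, and let $\chi\ge0$ be smooth with compact support in $U$. If $b$ is good and $b'=b-\chi$ satisfies $\omega_{b'}>0$, then $b'$ is good.
\end{lemma}

\begin{proof}
Let $\psi=\psi_j$ be a sequence for $b$. Below, $o(1)$ refers to $j\to\infty$ and constants do not depend on $j$.

\emph{Step 1. Replacement by a divisor in the ball.} Write $\omega=\ddc\rho_0$ on $U'$. The functions $N^{-1}\log|g|$, with $g$ holomorphic and $N\in\mathbb N$, are dense in the $L^1_{loc}$ topology among the psh functions on $U'$ \cite[Theorem 4.2.13]{H}. So for fixed $j$ there are functions
\[
\ell=N^{-1}\log|g|-\rho_0
\]
converging to $\psi$ in $L^1_{loc}(U')$. By Hartogs' lemma we may subtract small constants and assume $\ell\le\psi$ on $U$. Put
\[
u=\max(\ell,b),\qquad u'=\max(\ell,b'),\qquad h=\psi-u .
\]
The functions $u,u'$ are continuous and $\omega$-psh, and $0\le h\le\psi-b$ on $U$. Since $\omega_\ell=0$ away from the zeros of $g$,
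\begin{equation}\label{onbottom}
(u'-b')\,\omega_{u'}=0 .
\end{equation}
We also have
\begin{equation}\label{powers}
\omega_u^i\wedge\omega^{n-i}\le i\,\omega_u\wedge\omega_b^{i-1}\wedge\omega^{n-i}\le C\,\omega_u\wedge\omega^{n-1},\qquad1\le i\le n .
\end{equation}
To see this, approximate $u$ uniformly by $b+\sigma(\ell-b)$, where $\sigma$ is smooth and convex, $0\le\sigma'\le1$, and $\sigma=0$ near $-\infty$. The corresponding form is
\[
(1-\sigma')\,\omega_b+\sigma''\,d(\ell-b)\wedge d^c(\ell-b).
\]
It satisfies \eqref{powers} because the second term has rank at most one, and the inequality passes to the limit.

As $\ell\to\psi$, both $u$ and $u'$ tend to $\psi$ in $L^1_{loc}(U')$, and $\omega_u\to\omega_\psi$ weakly. We can therefore choose $\ell=\ell_j$ so that
\[
\int_U(\psi-u')\,\omega^n\le\frac1j,\qquad
\int_U(\psi-b)\,\omega_u\wedge\omega^{n-1}\le I_b(\psi)+\frac1j .
\]
Together with \eqref{powers} and $h\le\psi-u'$, this gives
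\begin{equation}\label{hsmall}
\int_Uh\,\omega_u^i\wedge\omega^{n-i}=o(1),\qquad0\le i\le n .
\end{equation}

\emph{Step 2. Patching.} Fix $\theta\in C_c^\infty(U)$ with $0\le\theta\le1$ and $\theta=1$ near $\supp\chi$. Let
\[
f=\theta u'+(1-\theta)\psi ,
\]
and let $v$ be the largest $\omega$-psh function on $M$ with $v\le f$. Then $b'\le v\le f\le\psi$, and $f\to0$ in $L^1$. Near $\supp d\theta$ we have $u'=u$. Hence
\[
\omega_f=\theta\,\omega_{u'}+(1-\theta)\,\omega_\psi-E,\qquad E=h\,\ddc\theta+d\theta\wedge d^ch+dh\wedge d^c\theta .
\]
By \eqref{hsmall}, Lemma \ref{stab} and the Cauchy-Schwarz inequality,
\begin{equation}\label{Esmall}
\int_M|E\wedge\omega_v^l\wedge\omega^{n-1-l}|=o(1),\qquad0\le l\le n-1 .
\end{equation}
Outside $\supp\chi$ we have $b'=b$ and $u'=u$. So \eqref{onbottom} gives
\[
(f-b')\,\theta\,\omega_{u'}=\theta(1-\theta)\,h\,\omega_u,\qquad
0\le(f-b')(1-\theta)\,\omega_\psi\le(\psi-b)\,\omega_\psi .
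\]
It follows from \eqref{hsmall} and \eqref{Esmall} that $I_{b'}(f)=o(1)$.

\emph{Step 3. The envelope is close to $f$.} Put $y=f-v\ge0$ and
\[
a_i=\int_My\,\omega_v^i\wedge\omega^{n-i} .
\]
Since $f$ is continuous, $\omega_v^n$ is carried by $\{v=f\}$ \cite{BT,GZ}. Thus $a_n=0$. For $1\le i\le n$ and $R=\omega_v^{i-1}\wedge\omega^{n-i}$, the inequality $\omega_f\ge-E$ and \eqref{Esmall} give
\[
e_i:=\int_Mdy\wedge d^cy\wedge R=\int_My\,(\omega_v-\omega_f)\wedge R\le a_i+o(1).
\]
Since $v$ is uniformly bounded, we also have
\[
a_{i-1}-a_i=\int_Mdy\wedge d^cv\wedge R\le C\sqrt{e_i}.
\]
By descending induction on $i$, all $a_i$ and $e_i$ tend to zero. In particular $y\to0$ in $W^{1,2}(M)$. The functions $v$ are bounded in $W^{1,2}(M)$, so \eqref{defI} gives $I_{b'}(v)=I_{b'}(f)+o(1)=o(1)$. Moreover $v\to0$ in $L^1$.

Finally, each $v$ is a decreasing limit of smooth $\omega$-psh functions \cite{BK}. These are bounded below by $b'$, and $I_{b'}$ is continuous along such limits \cite{BT}. A diagonal sequence shows that $b'$ is good.
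\end{proof}

\begin{proof}[Proof of Theorem \ref{deep}]
The function $b=0$ is good, with $\psi_j=0$. Let $\chi_1,\dots,\chi_r$ be a partition of unity supported in balls as in Lemma \ref{dig}. Choose $s>0$ with $t/s\in\mathbb N$, so small that
\[
\omega-s\,\ddc(\chi_1+\dots+\chi_i)>0,\qquad1\le i\le r .
\]
If a constant $b$ is good, then $r$ applications of Lemma \ref{dig} show that $b-s$ is good. Hence $-t$ is good.
\end{proof}

\section{the Monge-Amp\`ere case}

The induction on $k$ needs a localized form of Theorem \ref{main}. For a smooth real function $w$, put
\[
H_q(\alpha,w)=(-1)^q\big(F_q(\alpha)-F_{q-1}(\alpha+\ddc w)\big).
\]

\begin{theorem}\label{local}
Let $\alpha$ be a smooth closed real $(1,1)$-form and let $w\ge0$ be smooth. Then for all $q\ge0$,
\begin{equation}\label{localineq}
\int_{\supp w}H_q(\alpha,w)\,\omega^n\ge0 .
\end{equation}
\end{theorem}

Theorem \ref{main} follows by writing $\beta=\alpha+\ddc w$ with $w>0$. Outside $\supp w$, the function $H_q(\alpha,w)$ equals $|P(\alpha)|$ where the index is $q$ and vanishes elsewhere. So \eqref{localineq} implies
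\begin{equation}\label{weighted}
\int_M\rho\,H_q(\alpha,w)\,\omega^n\ge0
\end{equation}
for every bounded Borel function $\rho\ge0$ with $\rho=1$ on $\supp w$. Conversely, \eqref{weighted} for all continuous such $\rho$ implies \eqref{localineq}.

In the rest of this section $k=n$.

\begin{lemma}\label{exact}
Theorem \ref{local} holds when $k=n$ and $\alpha=\ddc\varphi$.
\end{lemma}

\begin{proof}
Let $W$ be a neighborhood of $\supp w$ with smooth boundary, and let $w_0\ge0$ be smooth with $\{w_0>0\}=W$. It suffices to treat $w+\varepsilon w_0$, since we can then let $\varepsilon\to0$ and shrink $W$. So assume $\{w>0\}=W$.

We use the mapping cone of the identity map between two weighted Dolbeault complexes. In degree $j$ it consists of pairs $\sigma=(s,s')$, where $s$ is a $(0,j)$-form with weight $e^{-p\varphi}$ and $s'$ is a $(0,j-1)$-form with weight $e^{-p(\varphi+w)}$. The differential is
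\[
D(s,s')=(\bar\p s,\ \sqrt p\,s-\bar\p s').
\]
This complex is elliptic. It is also acyclic, since $D(s,s')=0$ implies $(s,s')=D(s'/\sqrt p,0)$. Fix $0<\lambda<1/2$, and let $N_j$ be the number of eigenvalues at most $\lambda p$ of
\[
\mathcal E(\sigma)=\|D\sigma\|^2+\|D^*\sigma\|^2
\]
in degree $j$. The corresponding eigenspaces form a finite dimensional acyclic complex, so
\begin{equation}\label{alt}
\sum_{j=0}^q(-1)^{q-j}N_j\ge0 .
\end{equation}

Let $\mathcal E_0$ be the direct sum of the two Dolbeault quadratic forms. With each adjoint taken for its own weight,
\[
D^*(s,s')=(\bar\p^*s+\sqrt p\,e^{-pw}s',\ -\bar\p^*s').
\]
Therefore
\begin{equation}\label{compare}
\big|\mathcal E(\sigma)^{1/2}-\mathcal E_0(\sigma)^{1/2}\big|\le\sqrt p\,\|e^{-pw/2}\sigma\|\le\sqrt p\,\|\sigma\| .
\end{equation}
If $\sigma$ is supported in $M\setminus\overline W$, the two weights agree and the cross terms cancel. In that case
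\begin{equation}\label{gap}
\mathcal E(\sigma)=\mathcal E_0(\sigma)+p\|\sigma\|^2 .
\end{equation}

Let $\nu_j$ and $\nu'_j$ be the functions of Theorem \ref{weyl} for $\varphi$ and $\varphi+w$, taken to be zero unless $0\le j\le n$. Put $m_j(\lambda)=\int_W(\nu_j+\nu'_{j-1})(\cdot,\lambda)\,\omega^n$. We claim that
\begin{equation}\label{count}
m_j(\lambda/2)\le\liminf_{p\to\infty}p^{-n}N_j\le\limsup_{p\to\infty}p^{-n}N_j\le m_j(2\lambda).
\end{equation}

On any $U_1\Subset W$ the factor $e^{-pw/2}$ tends to zero uniformly. The lower bound follows from \eqref{compare}, the min-max principle and Theorem \ref{weyl}, on letting $U_1$ exhaust $W$.

For the upper bound, cover $M$ by smoothly bounded open sets $U_0\Subset M\setminus\overline W$, $U_1\Subset W$ and a thin neighborhood $U_2$ of $\p W$. Choose $\theta_i\in C_c^\infty(U_i)$ with $\sum\theta_i^2=1$. Then
\[
\sum_i\|\theta_i\sigma\|^2=\|\sigma\|^2,\qquad\sum_i\mathcal E(\theta_i\sigma)\le\mathcal E(\sigma)+C\|\sigma\|^2,
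\]
with $C$ independent of $p$. So $N_j$ is at most the total number of Dirichlet eigenvalues of $\mathcal E$ on $U_0,U_1,U_2$ which do not exceed $\lambda p+C$. For large $p$ there are none on $U_0$, by \eqref{gap}. On $U_1$ there are at most $m_j(2\lambda)p^n+o(p^n)$. On $U_2$, by \eqref{compare}, there are no more than the Dirichlet eigenvalues of $\mathcal E_0$ up to $4p$. Their number is at most $C'\vol(U_2)p^n+o(p^n)$, with $C'$ independent of $U_2$. Shrinking $U_2$ proves \eqref{count}.

Insert \eqref{count} into \eqref{alt} and let $\lambda\to0$. By the last statement of Theorem \ref{weyl}, the result is \eqref{localineq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local} for $k=n$]
Write $\alpha=\kappa_+-\kappa_-$ with $\kappa_\pm$ K\"ahler. The statement does not depend on $\omega$, so we take $\omega=\kappa_++\kappa_-$. Let $N\ge3$ be an integer and put $t=N^3$. Constants below do not depend on $N$.

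We choose $\psi_1,\dots,\psi_{2N}$ one after another from Theorem \ref{deep}, applied to $\kappa_+$ for odd indices and to $\kappa_-$ for even indices. Let $T_l=\kappa_\pm+\ddc\psi_l\ge0$ be the corresponding forms. Since the earlier forms are smooth, we can arrange that $-t\le\psi_l\le1$, $\|\psi_l\|_{L^1}\le1/N$ and
\begin{equation}\label{successive}
\int_{\{\psi_l>-3t/4\}}T_l\wedge(\omega+T_1+\dots+T_{l-1})^{n-1}\le\frac1N .
\end{equation}
Put
\[
\psi=\sum_l\psi_l,\qquad S=\frac1N\sum_lT_l=\omega+\frac1N\ddc\psi,\qquad Y=\{\psi>-t/2\}.
\]
On $Y$ every $\psi_l$ exceeds $-3t/4$. We claim that
\begin{equation}\label{shallow}
\int_YS^i\wedge\omega^{n-i}\le\frac CN,\qquad1\le i\le n .
\end{equation}
Expand $S^i=N^{-i}\sum T_{l_1}\wedge\dots\wedge T_{l_i}$. The largest index is repeated in only $O(N^{i-1})$ terms, and the total mass of each term is bounded by Stokes' theorem. Each of the other $O(N^i)$ terms has mass at most $1/N$ on $Y$, by \eqref{successive}. This proves \eqref{shallow}.

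The form
\[
\alpha_N=\alpha+\frac1N\sum_l(-1)^lT_l=\ddc\Big(\frac1N\sum_l(-1)^l\psi_l\Big)
\]
is $\ddc$-exact, and $\pm(\alpha_N-\alpha)\le S$. Fix a smooth function $\eta:\mathbb R\to[0,1]$ with $\eta=0$ on $(-\infty,-1/3]$ and $\eta=1$ on $[-1/4,\infty)$. Put
\[
w_N=\eta(\psi/t)\,w,\qquad\Theta=t^{-2}\,d\psi\wedge d^c\psi .
\]
Then
\begin{equation}\label{cutoff}
\ddc w_N=\eta\,\ddc w+\frac{\eta'}t\big(dw\wedge d^c\psi+d\psi\wedge d^cw+w\,\ddc\psi\big)+w\eta''\,\Theta ,
\end{equation}
so $\pm\ddc w_N\le C(\omega+S+\Theta)$. We have $\Theta\wedge\Theta=0$. Since $|\psi|\le2Nt$,
\[
\int_M\Theta\wedge(\omega+S)^{n-1}=-\frac N{t^2}\int_M\psi\,(S-\omega)\wedge(\omega+S)^{n-1}\le\frac{CN^2}t=\frac CN .
\]
The set $\{\psi<-t/4\}$ has volume at most $C/t$. With \eqref{shallow} we get
\begin{equation}\label{layer}
\int_{Y\cap\{\psi<-t/4\}}(\omega+S+\Theta)^n\le\frac CN .
\end{equation}

The set $Y\cap\supp w$ contains $\supp w_N$. Lemma \ref{exact} therefore gives
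\[
\int_{Y\cap\supp w}H_q(\alpha_N,w_N)\,\omega^n\ge0 .
\]
By Lemma \ref{lip} and \eqref{layer}, the part where $\psi<-t/4$ contributes $O(1/N)$. Where $\psi\ge-t/4$ we have $\ddc w_N=\ddc w$. There we may replace $\alpha_N$ by $\alpha$ with an error $O(1/N)$, by Lemma \ref{lip} and \eqref{shallow}. Hence $\int_{\supp w}H_q(\alpha,w)\,\omega^n\ge-C/N$, and we let $N\to\infty$.
\end{proof}

\section{the Hessian case}

To apply Lemma \ref{rankone} we need forms which are nearly of rank one, in directions on which two given linear functions nearly vanish. The next lemma produces them in a way that survives weak approximation.

\begin{lemma}\label{directions}
Let $\kappa$ be a K\"ahler form. Let $L_1,L_2$ be continuous fields of linear functions on real $(1,1)$-forms, with $L_1(\kappa)=L_2(\kappa)=0$. For every $\delta>0$ there are a K\"ahler form $\kappa'=\kappa+\ddc\phi$ with $|\phi|\le\delta$ and a continuous field of linear functions $\Lambda$ such that
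\[
|L_1(B)|+|L_2(B)|\le\Lambda(B)\quad\text{for all }B\ge0,\qquad\int_M\Lambda(\kappa')\,\omega^n\le\delta .
\]
\end{lemma}

\begin{proof}
Let $\tau>0$ be small. Constants below do not depend on $\tau$.

In a $\kappa$-unitary frame at a point, we identify forms with Hermitian matrices and write $L_i(B)=\tr(L_iB)$. The complex matrix $L_1+\sqrt{-1}L_2$ has trace zero, so it has zero diagonal in a suitable unitary frame \cite{F}. In this frame both $L_1$ and $L_2$ have zero diagonal.

We can therefore cover $M$, up to a null set, by finitely many disjoint open sets $V$ with the following property. Each $V$ has holomorphic coordinates in which the forms $\xi_l=\sqrt{-1}\,dz^l\wedge d\bar z^l$ and $\kappa_0=\sum\xi_l$ satisfy
\[
\pm(\kappa-\kappa_0)\le\tau\kappa_0,\qquad|L_i(\xi_l)|\le\tau .
\]
Choose $\theta\in C_c^\infty(V)$ with $0\le\theta\le1$ and $\int_V(1-\theta)\,\omega^n\le\tau\int_V\omega^n$. Let $a\ge0$ be a smooth $1$-periodic function of mean $1$ which vanishes outside $[0,\tau]+\mathbb Z$. Let $\gamma$ be periodic with $\gamma''=a-1$. For small $r>0$, define on each $V$
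\[
\phi=4(1-2\tau)\,r^2\,\theta\sum_l\gamma(\operatorname{Re}z^l/r),\qquad a_l=a(\operatorname{Re}z^l/r).
\]
Then $\phi$ extends by zero to a smooth function on $M$. For fixed $\tau$, as $r\to0$,
\[
\kappa'=\big(\kappa-(1-2\tau)\theta\kappa_0\big)+(1-2\tau)\,\theta\sum_la_l\,\xi_l+O(r)\qquad\text{on }V .
\]
The first term is at least $\tau\kappa_0$. So for small $r$ the form $\kappa'$ is K\"ahler and $|\phi|\le\delta$.

At each point write $\kappa'=\xi+B$, where $\xi$ is the term $(1-2\tau)\theta a_l\xi_l$ with the largest $a_l$. The other $a_l$ add up to at most $\sum_{l\ne l'}a_l1_{\{a_{l'}>0\}}$, a periodic function of mean at most $n^2\tau$. Hence for small $r$,
\[
\int_M|\xi|\,\omega^n\le C,\qquad\int_M|B|\,\omega^n\le C\tau,\qquad|L_i(\xi)|\le C\tau|\xi| .
\]

Now represent $L_i$ by a Hermitian matrix in a $\kappa'$-unitary frame. Let $\Lambda_i$ be the linear function represented by the absolute value of this matrix. It is well defined and continuous, and $|L_i|\le\Lambda_i$ on semipositive forms. Computing in a $\kappa$-unitary frame, and using that $\xi$ has rank at most one, we get
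\[
\Lambda_i(\kappa')^2\le n\tr(L_i\kappa'L_i\kappa')\le nL_i(\xi)^2+C|\xi||B|+C|B|^2 .
\]
Thus $\int_M\Lambda_i(\kappa')\,\omega^n\le C\sqrt\tau$. We take $\Lambda=\Lambda_1+\Lambda_2$ and $\tau$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local} for $k<n$]
We use descending induction on $k$. Write $\Omega=\kappa\wedge\Omega'$ as in section 2, and assume the theorem for $Q$. Put $\beta=\alpha+\ddc w$. Fix a continuous function $0\le\rho\le1$ with $\rho=1$ on $\supp w$.

Given $\delta>0$, apply Lemma \ref{directions} to the fields $L_\alpha$ and $L_\beta$ of \eqref{defL}. This gives $\kappa'$ and $\Lambda$. Given $0<\varepsilon<1$, apply Theorem \ref{deep} to $\kappa'$ with $t=\varepsilon^{-2}$. Write $\psi=\psi_j$ and $T=\kappa'+\ddc\psi$. Below, $o(1)$ refers to $j\to\infty$ with $\delta$ and $\varepsilon$ fixed. Constants may depend on $\delta$, but not on $\varepsilon$ or $j$.

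Put $W=\{\psi\le-t/4\}$. By Theorem \ref{deep} and Stokes' theorem,
\begin{equation}\label{facts}
\vol(W)=o(1),\qquad\int_{\{\psi>-t/3\}}T\wedge\omega^{n-1}=o(1),\qquad\int_MT^i\wedge\omega^{n-i}\le C .
\end{equation}

\emph{Step 1. Localization to $W$.} With $\eta$ and $\Theta=t^{-2}d\psi\wedge d^c\psi$ as in section 4, let
\[
\tilde w=\big(1-\eta(\psi/t)\big)\,w .
\]
Its support lies in $W\cap\supp w$. We apply \eqref{weighted} for $Q$ to the closed form $\alpha+\varepsilon T$, the function $\tilde w$ and the weight $\rho1_W$.

On $W$ we have $\ddc\tilde w=\ddc w$, except on $Z=W\cap\{\psi>-t/3\}$. As in \eqref{cutoff},
\[
\pm\ddc\tilde w\le C(\omega+\varepsilon T+\Theta).
\]
Integration by parts gives $\int_M\Theta\wedge(\omega+\varepsilon T)^{n-1}\le C/t=C\varepsilon^2$. With \eqref{facts} this yields
\[
\int_Z(\omega+\varepsilon T+\Theta)^n\le C\varepsilon^2+o(1).
\]
So Lemma \ref{lip} allows us to replace $\ddc\tilde w$ by $\ddc w$, and we obtain
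\begin{equation}\label{onW}
(-1)^q\int_W\rho\,\big(F^Q_q(\alpha+\varepsilon T)-F^Q_{q-1}(\beta+\varepsilon T)\big)\,\omega^n\ge-C\varepsilon^2-o(1).
\end{equation}

\emph{Step 2. The term of order $\varepsilon$.} Diagonalize $T$ with respect to $\omega$, measurably in the point. Write $T=\xi+B$, where $\xi$ is the rank one part belonging to the largest eigenvalue. Then $0\le B\le T$ and $|B|^2\omega^n\le CT^2\wedge\omega^{n-2}$. By \eqref{facts} and the Cauchy-Schwarz inequality,
\[
\int_W|B|\,\omega^n=o(1).
\]
Lemma \ref{lip} now gives
\begin{align*}
\int_W|F^Q_q(\alpha+\varepsilon T)-F^Q_q(\alpha+\varepsilon\xi)|\,\omega^n
&\le C\varepsilon\int_WB\wedge(\omega+\varepsilon T)^{n-1}\\
&\le C\varepsilon^2+o(1).
\end{align*}
By Lemma \ref{rankone},
\[
|F^Q_q(\alpha+\varepsilon\xi)-\varepsilon\,c(T)F_q(\alpha)|\le C(1+|B|)+3\varepsilon|L_\alpha(\xi)| ,
\]
and the integral of $C(1+|B|)$ over $W$ is $o(1)$. The same two estimates hold for $\beta$ and $q-1$. Moreover
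\[
|L_\alpha(\xi)|+|L_\beta(\xi)|\le\Lambda(\xi)\le\Lambda(T).
\]
We insert these estimates into \eqref{onW}. Since the mass of $T$ outside $W$ is $o(1)$, we get
\[
\varepsilon\int_M\rho\,c(T)\,H_q(\alpha,w)\,\omega^n\ge-3\varepsilon\int_M\Lambda(T)\,\omega^n-C\varepsilon^2-o(1).
\]

\emph{Step 3. Passage to the limit.} Both integrals are linear in $T$ with continuous coefficients, and $T\to\kappa'$ weakly in the sense of measures. Let $j\to\infty$, divide by $\varepsilon$, and let $\varepsilon\to0$. This gives
\[
\int_M\rho\,c(\kappa')\,H_q(\alpha,w)\,\omega^n\ge-3\delta .
\]
As $\delta\to0$, the positive forms $\kappa'$ converge weakly to $\kappa$, and $c(\kappa)=1$. We obtain \eqref{weighted} for $P$ and our continuous $\rho$. Letting $\rho$ decrease to the characteristic function of $\supp w$ gives \eqref{localineq}. This completes the proof of Theorem \ref{local}, and hence of Theorem \ref{main}.
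\end{proof}

\section{applications}

\subsection{Existence of $k$-positive currents}
We combine Theorem \ref{main} with a duality argument of the type introduced by Lamari \cite{L}.

\begin{proof}[Proof of Theorem \ref{existence}]
Let $\mathcal U$ be the set of smooth real $(n-1,n-1)$-forms $G$ such that $B\wedge G>0$ for all $x$ and all $B\in\overline\Gamma_x\setminus\{0\}$. It is a convex cone, open in the $C^0$ topology, and its elements are positive definite.

The closed form $G_0=\omega^{k-1}\wedge\Omega$ lies in $\mathcal U$. Indeed, suppose $B\in\overline\Gamma_x$ and $B\wedge G_0\le0$. Then all eigenvalues of $B$ vanish, so $B\wedge G_0=B^2\wedge\omega^{k-2}\wedge\Omega=0$. The equality case of Alexandrov's inequality for mixed discriminants gives $B=0$.

For $G\in\mathcal U$ define the continuous positive volume form
\[
h_G(x)=\inf\{B\wedge G:\ B\in\Gamma_x,\ B^k\wedge\Omega\ge\mu\}.
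\]
It is concave and homogeneous of degree one in $G$. We claim that
\begin{equation}\label{dual}
\int_M\alpha\wedge G\ge\int_Mh_G\qquad\text{if }G\in\mathcal U\text{ and }\ddc G=0 .
\end{equation}
If not, there is a smooth top degree form $\nu<h_G$ with $\int_M\nu=\int_M\alpha\wedge G$. Since $G>0$ and $\ddc G=0$, the linear elliptic equation $(\alpha+\ddc w)\wedge G=\nu$ has a smooth solution. The form $\beta=\alpha+\ddc w$ then satisfies $\beta^k\wedge\Omega<\mu$ wherever $\beta\in\Gamma_x$. Theorem \ref{main} with $q=1$ gives
\[
m\le\int_{M(\beta,\le0)}\beta^k\wedge\Omega<\int_M\mu=m,
\]
a contradiction.

The space of $\ddc$-closed forms meets the open cone $\mathcal U$. By \eqref{dual} and the Hahn-Banach theorem, the functional $G\mapsto\int_M\alpha\wedge G$ on this space extends to a linear functional $T$ on all smooth real $(n-1,n-1)$-forms, with
\[
T(G)\ge\int_Mh_G\qquad\text{for }G\in\mathcal U .
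\]
Since $T$ is nonnegative on a $C^0$-open cone, it is a current of order zero. The difference $T-\alpha$ annihilates all $\ddc$-closed forms, so $T=\alpha+\ddc u$.

Multiplying $G$ by positive functions, we find $T\wedge G\ge h_G$ as measures. In particular $T$ is $k$-positive. Also $T_{ac}\wedge G\ge h_G$ almost everywhere, simultaneously for a countable dense set of $G\in\mathcal U$. The closed convex set $\{B\in\Gamma_x:B^k\wedge\Omega\ge\mu\}$ is the intersection of these half-spaces. Hence $T_{ac}^k\wedge\Omega\ge\mu$.

Since $F_1$ is continuous, $\alpha-\varepsilon\omega$ also has positive Morse integral for small $\varepsilon$. This proves the last statement.
\end{proof}

We check the lower bound for $m$ stated in the introduction. Let $A,B\in\Gamma_x$, and let $b_1,\dots,b_k>0$ be the eigenvalues of $B$ with respect to $A$. Then $P(A-B)=P(A)\prod(1-b_j)$, and the index of $A-B$ is the number of $b_j>1$. Considering the cases of index $0$, $1$ and at least $2$, we get
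\[
F_1(A-B)\,\omega^n\ge P(A)\Big(1-\sum_jb_j\Big)\,\omega^n=(A^k-kA^{k-1}\wedge B)\wedge\Omega .
\]

\subsection{Operators with lower order terms}
Let $g(z)=\sum g_iz^i$ be a real polynomial with $g(0)=1$ and only real roots, or a locally uniform limit of such polynomials. Define
\[
\Phi(\alpha)=\sum_{i=0}^k\frac{k!}{(k-i)!}\,g_i\,\alpha^{k-i}\wedge\omega^i\wedge\Omega .
\]

\begin{corollary}
The polynomial $t\mapsto\Phi(\alpha-t\omega)/\omega^n$ has $k$ real roots. If the index is defined as the number of negative roots, then Theorem \ref{main} holds with $\Phi(\alpha)$ and $\Phi(\beta)$ in place of $\alpha^k\wedge\Omega$ and $\beta^k\wedge\Omega$.
\end{corollary}

\begin{proof}
The leading coefficient of the polynomial does not depend on $g$. Its roots, and hence the Morse integrands, are therefore continuous in $g$. So we may assume $g(z)=\prod_{i=1}^r(1+c_iz)$.

Let $\widetilde M$ be the product of $M$ with $r$ elliptic curves, with K\"ahler forms $e_1,\dots,e_r$ of area one. Put
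\[
\tilde\alpha=\alpha+\sum_ic_ie_i,\qquad\tilde\beta=\beta+\sum_ic_ie_i,\qquad
\widetilde\Omega=\Omega\wedge(\omega+e_1)\wedge\dots\wedge(\omega+e_r).
\]
Expanding, we find
\[
(\tilde\alpha-t\omega)^k\wedge\widetilde\Omega=\Phi(\alpha-t\omega)\wedge e_1\wedge\dots\wedge e_r .
\]
The factors of $\widetilde\Omega$ are closed and semipositive. Add $s(\omega+\sum e_i)$ to each of them, with $s>0$, and apply Theorem \ref{main} on $\widetilde M$ to $\tilde\alpha$ and $\tilde\beta$. The form $\omega$ is semipositive on $\widetilde M$ and $\omega^k\wedge\widetilde\Omega>0$. So it lies in the G\aa rding cone of the perturbed operator, and we may use it to compute the index. Letting $s\to0$ gives both statements.
\end{proof}

A linear $g$ gives the operators $(\alpha^k-c\,\alpha^{k-1}\wedge\omega)\wedge\Omega$ for all real $c$. For $k=n$ these include the operator of the $J$-equation. Taking $k=n$ and $g(z)=\sin(\vartheta-z)/\sin\vartheta$, with $0<\vartheta<\pi$, gives the deformed Hermitian-Yang-Mills operator
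\[
\operatorname{Re}(\alpha+\sqrt{-1}\omega)^n-\cot\vartheta\,\operatorname{Im}(\alpha+\sqrt{-1}\omega)^n .
\]

\end{document}
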